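# Ulam's conjecture fails for Anosov diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Ulam's finite Markov approximations of a smooth Anosov diffeomorphism need not converge to its SRB measure. They fail for an explicit analytic map of $\mathbb T^4$ with uniform cubic grids, and for a $C^\infty$ map with the standard dyadic grids. For every transitive Anosov diffeomorphism with singular SRB measure we determine all possible limits over arbitrary partitions. On $\mathbb T^2$, convergence holds for all partitions of bounded complexity if and only if the SRB measure is absolutely continuous.

## 1. Introduction

Let $T$ be a $C^\infty$ diffeomorphism of a closed connected manifold $M$ with normalized Riemannian volume $m$. A *partition* $\mathcal P$ consists of finitely many Borel cells of positive volume with null boundaries. Its *mesh* is the largest diameter of a cell. Ulam [U] proposed approximating $T$ by the stochastic matrix
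$$p_{CD}=\frac{m(C\cap T^{-1}D)}{m(C)},\qquad C,D\in\mathcal P .$$
A stationary vector $\pi$ gives the *Ulam measure* $\mu_{\mathcal P}=\sum_C\pi_Cm_C$, where $m_C$ is normalized volume on $C$. It is unique when $T$ is transitive (Lemma 1).

Ulam's conjecture, in its form for SRB measures [BK, §3.4], asserts that $\mu_{\mathcal P}$ converges weakly to the SRB measure $\mu_T$ as the mesh tends to zero.

### Previous results

Convergence is known for piecewise expanding interval maps (Li [Li], Blank–Keller [BK]) and for classes of piecewise expanding maps in higher dimension (Ding–Zhou [DZ]).

For Anosov maps, Froyland [F] proved convergence in dimension two along Markov partitions. Dellnitz–Junge [DJ] and Blank–Keller–Liverani [BKL] proved convergence after adding noise. Crimmins–Froyland [CF] obtained convergent Fourier schemes. For recent certified Ulam approximation with additive noise, see [N].

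Blank, Keller and Liverani showed that Ulam's unmodified method can produce spurious eigenvalues. They left the invariant measure open: "What is still possible is that the leading eigenfunction – the SRB measure – may be stable for the class of maps we consider." Blank's counterexample to the conjecture [B1] is discontinuous at a periodic point, and [B2] describes it as the only one known. I know of no earlier smooth counterexample.

### New results

Put
$$A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad \gamma=\frac{1+\sqrt5}2,\qquad \lambda=\gamma^2,\qquad v=(\gamma,1),$$
so that $Av=\lambda v$. Fix $0<\varepsilon<1$. For $x,y\in\mathbb T^2$ define
$$g(x)=\frac{\varepsilon}{2\pi}\sin 2\pi x_1,\qquad G(x)=Ax+g(x)v,\qquad F(x,y)=(Gx,Ay).$$

**Theorem A.** *The map $F$ is an analytic Anosov diffeomorphism of $\mathbb T^4$. There are lattice tilings $\mathcal C_n$ of $\mathbb T^4$ by congruent cubes, with mesh tending to zero, such that $\mu_F$ is not a limit point of the Ulam measures $\mu_{\mathcal C_n}$.*

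These cubes are rotated relative to the axes. Let $\mathcal G_N$ denote the standard axis-parallel grid of side $1/N$.

**Theorem B.** *There is a $C^\infty$ Anosov diffeomorphism $T$ of $\mathbb T^4$ whose Ulam measures for the dyadic grids $\mathcal G_{2^k}$ do not converge to $\mu_T$. The same holds on $\mathbb T^d$ for every $d\ge6$.*

Call a transitive Anosov diffeomorphism *dissipative* if its SRB measure is singular. This condition is open and dense.

**Theorem C.** *Let $T$ be a dissipative transitive Anosov diffeomorphism. A probability measure $\nu$ is a limit of Ulam measures along partitions with mesh tending to zero if and only if it is invariant and*
$$\int\log|\det DT|\,d\nu\le0 .$$

The partitions used in Theorem C have cells of very different sizes. To exclude this, call $\mathcal P$ an *$(N,L)$-partition* of $\mathbb T^d$ if each cell is a union of cubes of $\mathcal G_{LN}$ and lies in one cube of $\mathcal G_N$. Cells need not be connected.

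**Theorem D.** *Let $T$ be an Anosov diffeomorphism of $\mathbb T^d$.*

1. *If $d=2$ and $T$ is dissipative, there are $L$ and $(N,L)$-partitions $\mathcal P_N$ such that $\mu_T$ is not a limit point of $\mu_{\mathcal P_N}$.*
2. *If $T$ is not dissipative, then for each $L$ and all $(N,L)$-partitions $\mathcal P$, the densities of $\mu_{\mathcal P}$ and $\mu_T$ differ by $O(N^{-1}\log N)$ in $L^2$.*

We do not decide convergence on uniform grids in dimensions 2, 3 and 5, or on uniform grids for generic maps.

### Method

We start from the idea of Bahsoun, Hu and Vaienti [BHV]. The stationary measures of a perturbed system can be located by following its pseudo-orbits. They live on the *least elements*, the classes that pseudo-orbits cannot leave.

In Ulam's method the partition determines the pseudo-orbits and their weights. For Theorem C we build a class that is a least element up to an exponentially small leak. Theorem D(1) uses a bounded version of the same steering. For Theorems A and B we compute the weights along pseudo-orbits of a uniform grid. That computation borrows Erdős's observation [E] that Pisot numbers produce nonvanishing infinite Fourier products. The inequality in Theorem C is a coarse-grained form of Ruelle's positivity of entropy production [R].

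## 2. Preliminaries

Write $\psi=\log|\det DT|$, and let $J^u$ be the unstable Jacobian. We use the following classical facts about transitive Anosov diffeomorphisms.

* **(F1)** The measure $\mu_T$ is the unique invariant probability with absolutely continuous conditionals on unstable leaves. It is the equilibrium state of $-\log J^u$, its entropy is $\mu_T(\log J^u)$, and it mixes $C^1$ observables exponentially. Hölder potentials with the same equilibrium state differ by a constant plus a continuous coboundary [Bo].
* **(F2)** Either $\mu_T$ has a smooth positive density, or it is singular and $\mu_T(\psi)<0$ [Bo, Ch. 4; LMM; R].
* **(F3)** Periodic-orbit measures are dense among invariant probabilities [S].
* **(F4)** Every Anosov diffeomorphism of a torus is topologically conjugate to its linear part. In particular it is transitive, has a fixed point, and has a minimal unstable foliation [KH].

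We also use bounded distortion and absolute continuity of the invariant foliations. Unnumbered constants $c,C$ in estimates may change from line to line.

The *Ulam chain* chooses $Z_t$ uniformly in the cell containing $TZ_{t-1}$. Its stationary measures are the Ulam measures, and they satisfy
$$\mu_{\mathcal P}(T^{-1}C)=\mu_{\mathcal P}(C)\qquad(C\in\mathcal P).\tag{1}$$
If the mesh is at most $h$, its paths are $h$-pseudo-orbits. With $\omega_f$ the modulus of continuity of $f$, (1) gives
$$|\mu_{\mathcal P}(f)-\mu_{\mathcal P}(f\circ T)|\le\omega_f(h).\tag{2}$$
Hence all limits as $h\to0$ are invariant.

The least elements of this chain are its closed communicating classes.

**Lemma 1.** *If $T$ is transitive, the only least element is $\mathcal P$ itself. Thus the Ulam matrix is irreducible.*

*Proof.* Let $S$ be the union of the cells of a least element, and let $K$ be the closure of its interior. Then $K=S$ and $TS\subset S$ up to null sets. The open set $T(\operatorname{int}S)\setminus K$ is null, hence empty. So $TK\subset K$. Since $K$ has interior, transitivity gives $K=M$. ∎

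## 3. Uniform cubes: proof of Theorem A

Write $e(t)=e^{2\pi it}$. Let $P_u,P_s$ be the orthogonal eigenprojections of the symmetric matrix $A$.

### 3.1 The map

We have $DG(x)v=(\lambda+\varepsilon\gamma\cos2\pi x_1)v$, and this factor is at least $\lambda-\varepsilon\gamma>1$. On $\mathbb R^2/\mathbb Rv$ the derivative acts by $\lambda^{-1}$. So $G$ is a local diffeomorphism of degree one, hence a diffeomorphism, and it is Anosov. Therefore $F$ is Anosov, and $\mu_F=\mu_G\times m$ by (F1).

Define the continuous maps
$$\rho=\sum_{i\ge0}\lambda^{-i-1}g\circ G^i,\qquad H(x)=x+\rho(x)v .$$
Since $g+\rho\circ G=\lambda\rho$, we have $H\circ G=A\circ H$.

**Lemma 2.** *There is $q\in\mathbb Z^2\setminus\{0\}$ with $\mu_G\big(e(-q\cdot H)\big)\ne0$.*

*Proof.* Otherwise $H_*\mu_G=m$, so $\mu_G$ has entropy at least $\log\lambda=h_{\rm top}(G)$. It is then also the equilibrium state of $0$. By (F1), $\log J^u$ is cohomologous to a constant, which must be the entropy $\log\lambda$. But at the fixed point $0$ we have $J^u=\lambda+\varepsilon\gamma$. ∎

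### 3.2 The grids

Consider the integer matrix
$$B_n=\begin{pmatrix}A^n&-A^{-n}\\A^{-n}&A^n\end{pmatrix},\qquad B_n^{\mathsf T}B_n=(\lambda^{2n}+\lambda^{-2n})I .$$
The sets $B_n^{-1}(k+[0,1)^4)$, $k\in\mathbb Z^4$, are congruent cubes of diameter at most $2\lambda^{-n}$. They form a $\mathbb Z^4$-periodic tiling, which defines $\mathcal C_n$.

Let $\Pi_n$ be averaging over these cubes. It acts on measures by $(\Pi_n\nu)(f)=\nu(\Pi_nf)$.

The last two grid coordinates are $\zeta=A^{-n}x+A^ny\in\mathbb R^2$. On the universal cover,
$$\zeta\circ F=A\zeta+\lambda^{-n}g(x)v.\tag{3}$$
Integer and fractional parts are taken coordinatewise. The fractional part $\{\zeta\}$ is well defined on $\mathbb T^4$.

For $t$ uniform in $[0,1)^2$, the vector $\lfloor At\rfloor$ takes the values $(0,0),(1,0),(1,1),(2,1)$ with probability $1/4$ each. For $\xi\in\mathbb R^2$ its characteristic function is
$$\kappa(\xi)=\tfrac14\big(1+e(\xi_1)\big)\big(1+e(\xi_1+\xi_2)\big).$$
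For $q\in\mathbb Z^2$ put
$$\theta_j=\lambda^jP_uq=A^jq-\lambda^{-j}P_sq,\qquad K(q)=\prod_{j\in\mathbb Z}\kappa(\theta_j).$$
The two expressions for $\theta_j$ give $|\kappa(\theta_j)-1|\le C\lambda^{-|j|}$, so the product converges absolutely.

No factor vanishes. Indeed $\sqrt5\,\theta_j=(A-\lambda^{-1})A^jq$ has algebraic integer coordinates, whereas an odd multiple of $\sqrt5/2$ is not an algebraic integer. Hence
$$K(q)\ne0.\tag{4}$$

### 3.3 The grid couples the two factors

We allow errors in the next statement because Theorem B needs them. The norm on measures is dual to the supremum norm.

**Proposition 3.** *Let probability measures $\nu_n$ on $\mathbb T^4$ converge weakly to $\nu$ along a sequence $n\to\infty$. Suppose that*

* **(H1)** *$|\nu_n(f)-\nu_n(f\circ F)|\le\omega_f(L_0\lambda^{-n})$ for all continuous $f$;*
* **(H2)** *$\limsup\big(\|\nu_n-\Pi_n\nu_n\|+\|\Pi_n\nu_n-\Pi_nF_*\nu_n\|\big)\le\beta$.*

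*Then for all $q\in\mathbb Z^2$ and all integers $J\ge1$,*
$$\Big|\nu\big(e(q\cdot y)\big)-K(q)\,\nu\big(e(-q\cdot Hx)\big)\Big|\le C(q,L_0)\lambda^{-J}+2J\beta .$$

*Proof.* Define on $\mathbb T^4$
$$W_j=e\big(A^{n+j}q\cdot y-\theta_j\cdot\{\zeta\}\big).\tag{5}$$
We have $A^{j-n}q\cdot x+A^{j+n}q\cdot y=A^jq\cdot\zeta\equiv A^jq\cdot\{\zeta\}\pmod 1$. So also
$$W_j=e\big(-A^{j-n}q\cdot x+\lambda^{-j}P_sq\cdot\{\zeta\}\big).\tag{6}$$
Below, $|j|\le J$, and $o(1)$ refers to $n\to\infty$ with $J$ fixed.

*Step 1: frequencies at the grid scale.* On any fixed bounded subset of $\mathbb R^4$,
$$\theta_j\cdot\zeta-A^{n+j}q\cdot y=\lambda^{j-n}P_uq\cdot x-\lambda^{-n-j}P_sq\cdot y=o(1).$$
On such a set, therefore,
$$W_j=e(\theta_j\cdot\lfloor\zeta\rfloor)+o(1).\tag{7}$$
In particular $\Pi_nW_j=W_j+o(1)$ uniformly.

Lift all cells to a fixed bounded set. On one cell, $\zeta=k+t$ with $k\in\mathbb Z^2$ constant and $t$ uniform in $[0,1)^2$. By (3), $\lfloor\zeta\circ F\rfloor=Ak+\lfloor At\rfloor$ outside a fraction $O(\lambda^{-n})$ of the cell. Since $A\theta_j=\theta_{j+1}$, (7) gives, uniformly,
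$$\Pi_n(W_j\circ F)=\kappa(\theta_j)W_{j+1}+o(1).$$
Now compare successively
$$\nu_n(W_j),\quad(\Pi_n\nu_n)(W_j),\quad(\Pi_nF_*\nu_n)(W_j),\quad\nu_n(W_j\circ F),\quad(\Pi_n\nu_n)(W_j\circ F).$$
The first and third differences are $o(1)$, and (H2) bounds the other two. Hence
$$|\nu_n(W_j)-\kappa(\theta_j)\nu_n(W_{j+1})|\le\beta+o(1).$$
Iterate over $-J\le j<J$, using $|\kappa|\le1$ and the bound on the tails of the product:
$$|\nu_n(W_{-J})-K(q)\nu_n(W_J)|\le C\lambda^{-J}+2J\beta+o(1).\tag{8}$$

*Step 2: the $y$ end.* Let $f_i=e(A^iq\cdot y)$. Then $f_i\circ F=f_{i+1}$, so (H1) gives $|\nu_n(f_i)-\nu_n(f_{i+1})|\le C\lambda^{i-n}$ for $i\ge0$. By (5), $|W_{-J}-f_{n-J}|\le C\lambda^{-J}$. Summing over $0\le i<n-J$,
$$|\nu_n(W_{-J})-\nu_n(e(q\cdot y))|\le C\lambda^{-J}.\tag{9}$$

*Step 3: the $x$ end.* Let
$$u_i=e(-A^{-i}q\cdot Hx)=e\big(-A^{-i}q\cdot x-\lambda^{-i}(q\cdot v)\rho(x)\big).$$
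Then $u_i\circ F=u_{i-1}$, so for $i\ge1$, (H1) gives
$$|\nu_n(u_i)-\nu_n(u_{i-1})|\le C\lambda^{i-n}+C\lambda^{-i}\omega_\rho(L_0\lambda^{-n}).$$
By (6), $|W_J-u_{n-J}|\le C\lambda^{-J}+o(1)$. Summing over $1\le i\le n-J$,
$$|\nu_n(W_J)-\nu_n(e(-q\cdot Hx))|\le C\lambda^{-J}+o(1).\tag{10}$$

Combine (8)–(10) and let $n\to\infty$. ∎

**Proof of Theorem A.** By (1) and (2), the measures $\mu_{\mathcal C_n}$ satisfy the hypotheses with $L_0=2$ and $\beta=0$. Letting $J\to\infty$, every limit point $\nu$ satisfies
$$\int e(q\cdot y)\,d\nu=K(q)\int e(-q\cdot Hx)\,d\nu\qquad(q\in\mathbb Z^2).$$
Take $q$ from Lemma 2. For $\nu=\mu_G\times m$ the left side vanishes, and by (4) the right side does not. ∎

## 4. The standard grid: proof of Theorem B

We conjugate $F$ so that the standard grid nearly coincides with $\mathcal C_n$ on most of the torus. Note that
$$B_n=\lambda^nR+O(\lambda^{-n}),\qquad R=\begin{pmatrix}P_u&-P_s\\P_s&P_u\end{pmatrix}\in SO(4).$$

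**The scale.** Since $\log2/\log\lambda$ is irrational, for every $j$ the open set
$$\{a>4:\ |2^k/a-\lambda^n|<1/j\text{ for some }k,n\ge j\}$$
is dense in $(4,\infty)$. By Baire's theorem, some $a$ lies in all these sets. Fix it. Along a sequence of pairs $(N,n)$ with $N$ a power of $2$ and $n\to\infty$, the matrices $B'_n=(N/a)R$ then satisfy
$$\|B_n'-B_n\|\to0.\tag{11}$$

**The conjugacy.** Choose a diffeomorphism $\Phi_0$ of $\mathbb T^4$ equal to $R^{-1}$ on $|z|\le1/4$ and to the identity outside $|z|\le1/3$. One obtains it by rotating the intermediate spheres along a path in $SO(4)$.

For small $\delta>0$, choose a smooth circle diffeomorphism $\varphi$ with $0<\varphi'\le a$ and $\varphi(t)=at$ for $|t|\le(\frac12-\delta)/a$. Put
$$\Phi=(\varphi\times\varphi\times\varphi\times\varphi)\circ\Phi_0,\qquad T=\Phi^{-1}F\Phi,\qquad \Omega=[-\tfrac12+\delta,\tfrac12-\delta]^4.$$
Then $\Phi^{-1}=R/a$ on $\Omega$. The Lipschitz constant of $\Phi$ is at most $a\operatorname{Lip}\Phi_0$, independently of $\delta$. Also $\Phi_*\mu_T=\mu_F$.

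Let $b=\mu_F(\mathbb T^4\setminus\operatorname{int}\Omega)$. The unstable planes of $F$ are transverse to the coordinate hyperplanes, so these hyperplanes are $\mu_F$-null. Hence $b\to0$ as $\delta\to0$.

**The hypotheses of Proposition 3.** Let $\nu_n$ be the image under $\Phi$ of the Ulam measure of $T$ for $\mathcal G_N$. Suppose that $\nu_n\to\mu_F$.

By (1), $\nu_n$ and $F_*\nu_n$ agree on the cells of $\Phi\mathcal G_N$. So (H1) holds for large $n$ with $L_0=3\operatorname{Lip}\Phi_0$.

For $k\in\mathbb Z^4$ put $C_k=B_n^{-1}(k+[0,1)^4)$ and $C_k'=(B_n')^{-1}(k+[0,1)^4)$. Call $k$ *good* if $C_k'\subset\Omega$. For good $k$, the set $C_k'$ is a cell of $\Phi\mathcal G_N$ on which $\nu_n$ is uniform. For large $n$ the corresponding $C_k$ are distinct cells of $\mathcal C_n$. By weak convergence, the other cells of $\Phi\mathcal G_N$ have total mass at most $b+o(1)$ under $\nu_n$, and hence also under $F_*\nu_n$.

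By (11), all the sets $C_k\triangle C_k'$ with $k$ good lie in an $o(\lambda^{-n})$-neighbourhood $S$ of the faces of $\mathcal C_n$. Both $S$ and $F^{-1}S$ occupy a fraction $o(1)$ of each good $C_k'$, uniformly in $k$. This is because $C'_k$ and $FC_k'$ meet boundedly many cubes and $F$ has Jacobian bounded below.

Thus $D=\bigcup_{k\text{ good}}(C_k\cap C_k')$ satisfies $F_*\nu_n(D^c)\le2b+o(1)$. Put
$$\tilde\nu_n=\sum_{k\text{ good}}\nu_n(C_k')\,m_{C_k}=\sum_{k\text{ good}}F_*\nu_n(C_k')\,m_{C_k}.$$
The two expressions give, respectively,
$$\|\nu_n-\tilde\nu_n\|\le b+o(1),\qquad\|\Pi_nF_*\nu_n-\tilde\nu_n\|\le2F_*\nu_n(D^c)\le4b+o(1).$$
Since $\Pi_n$ is a contraction fixing $\tilde\nu_n$, (H2) holds with $\beta=7b$.

**Conclusion.** For $q$ from Lemma 2, Proposition 3 gives
$$0<\Delta:=\big|K(q)\,\mu_G(e(-q\cdot H))\big|\le C(q,L_0)\lambda^{-J}+14Jb .$$
Neither $\Delta$ nor $C(q,L_0)$ depends on $\delta$. Choose $J$ so that the first term is below $\Delta/2$, and then $\delta$ so that the second is below $\Delta/2$. For this $\delta$ we have a contradiction.

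For $d\ge6$, take the product of $T$ with a hyperbolic automorphism of $\mathbb T^{d-4}$. Its Ulam measures and its SRB measure project to those of $T$. ∎

## 5. Almost least elements: proof of Theorem C

**Necessity.** Invariance follows from (2). Let $f$ and $f_1$ be the densities of $\mu_{\mathcal P}$ and $T_*\mu_{\mathcal P}$. By (1), $f$ is the cell average of $f_1$. Jensen's inequality and a change of variables give
$$\int f\log f\,dm\le\int f_1\log f_1\,dm=\int f\log f\,dm-\mu_{\mathcal P}(\psi).$$
So $\mu_{\mathcal P}(\psi)\le0$, and this passes to limits.

**Sufficiency.** The set of limits is closed. If $\nu$ is invariant and $\nu(\psi)\le0$, then by (F2) the measure $(1-t)\nu+t\mu_T$ gives $\psi$ a negative integral for $0<t\le1$. By (F3), it therefore suffices to obtain the measure on the orbit of a point $p$ of least period $\tau$ with $|\det DT^\tau(p)|<1$.

Put $S=T^\tau$. Fix $h>0$ and a partition $\mathcal Q$ of mesh less than $h$.

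*Step 1: disjoint passages near $p$.* Take a Hartman–Grobman box $V$ around $p$, in which $S$ is a linear map $(S_s,S_u)$ with $S_s$ and $S_u^{-1}$ contractions. Make $V$ so small that $V,TV,\dots,T^{\tau-1}V$ are disjoint and have diameter less than $h$, and that $|\det DS|\le e^{-\sigma}<1$ on $V$.

Choose small nonzero stable and unstable vectors $a,b$. Choose neighbourhoods $N_a,N_b$ of them such that the sets $S_s^iN_a$, $i\ge0$, are pairwise disjoint, and likewise the sets $S_u^{-i}N_b$.

Let $\Lambda>\operatorname{Lip}S$. Let $U_k$ be the closed Riemannian ball of radius $c_0\Lambda^{-k}$ around the point $(a,S_u^{-k}b)$. Its points follow the centre within distance $c_0$ for $k$ iterates of $S$. If $c_0$ is small, uniform continuity of the chart gives
$$S^iU_k\subset V\cap\big(S_s^iN_a\times S_u^{i-k}N_b\big)\qquad(0\le i\le k).$$
Consequently the sets $T^iU_k$, with $k\ge1$ and $0\le i\le k\tau$, are pairwise disjoint.

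The exit sets $E_k=S^kU_k$ satisfy $m(E_k)\le e^{-\sigma k}m(U_k)$. Consecutive balls have comparable volumes, so
$$\frac{m(E_{k-1})+m(E_k)}{m(U_k)}\le C_1e^{-\sigma k}.\tag{12}$$
For $k_0<n\le\infty$, let $X_n$ be the union of the sets $T^iU_k$ over integers $k_0\le k\le n$ and $0\le i\le k\tau$. Fix $k_0$ so large that
$$\sum_{k\ge k_0}C_1e^{-\sigma k}<\tfrac12,\qquad m(X_\infty)<\tfrac12\min_{Q\in\mathcal Q}m(Q).$$
The diameters of the $T^iU_k$ tend to zero as $k\to\infty$. So the closure of $X_\infty$ adds only points on the orbits of $(a,0)$, $(0,b)$ and $p$. In particular $X_\infty$ has null boundary.

*Step 2: the partition.* For finite $n>k_0$, let $\mathcal P_n$ consist of:

* the outer cells $Q\setminus X_n$, for $Q\in\mathcal Q$;
* the sets $T^iU_k$, for $k_0\le k\le n$ and $0<i<k\tau$;
* the set $U_{k_0}$, the sets $E_{k-1}\cup U_k$ for $k_0<k<n$, and the set $E_{n-1}\cup U_n\cup E_n$.

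Its mesh is less than $h$.

Start the chain uniformly in the cell containing $U_k$. By (12), with probability at least $1-C_1e^{-\sigma k}$ it lies in $U_k$. It then follows $TU_k,T^2U_k,\dots$ and reaches the cell containing $U_{\min(k+1,n)}$ after $k\tau$ steps.

Let $\mathcal L$ be the last loop, consisting of the cells containing $T^iU_n$ for $0\le i<n\tau$. The chain leaves $\mathcal L$ with probability at most $C_1e^{-\sigma n}$ per step. From every cell in $X_n$ it reaches $\mathcal L$ within $\tau n^2$ steps with probability at least $1/2$.

*Step 3: return times.* Apply Lemma 1 to the fixed partition formed by $X_\infty$ and the sets $Q\setminus X_\infty$. Each of its outer cells is joined to $X_\infty$ by a path of positive probability through outer cells. These finitely many transition probabilities are the limits of the corresponding ones with $X_n$ in place of $X_\infty$.

So for large $n$, the chain enters $X_n$ from any outer cell within $\#\mathcal Q$ steps with probability at least $c>0$, where $c$ does not depend on $n$. The expected time to hit $\mathcal L$ from any cell is therefore at most $Cn^2$.

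The stationary mass outside $\mathcal L$ is the stationary rate of exits multiplied by the mean excursion length. It is at most $Cn^2e^{-\sigma n}$. Choose $n$ so that this is less than $h$.

We have found a partition of mesh less than $h$ whose Ulam measure gives mass at least $1-h$ to the $h$-neighbourhood of the orbit of $p$. Every limit as $h\to0$ is invariant and supported on that orbit, so it is the periodic measure. ∎

## 6. Dimension two: proof of Theorem D(1)

Put $\sigma=-\mu_T(\psi)>0$. Let $p$ be a fixed point, and fix a small $r>0$ with $\mu_T(\overline B(p,3r))<1$.

We merge a set of points having a typical past with a larger set of points having an atypical future. A pseudo-orbit passing through the surrounding square is then likely to be atypical on one side or the other.

### 6.1 Tracking pseudo-orbits

Take an adapted metric and the norms $|w|_z=\max(\|w^u\|,\|w^s\|)$. The operator norm of $DT(z)$ is then the Hölder function $J^u(z)$. Choose $1<\lambda_0\le\Lambda$ such that $J^u$ and its analogue for $T^{-1}$ take values in $[\lambda_0,\Lambda]$. Put $D_i(z)=\prod_{j<i}J^u(T^jz)$. Everything in this subsection also applies to $T^{-1}$.

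**Lemma 4.** *There are $r_1,C_0>0$ with the following property. Suppose $d(z_0,z)\le\epsilon_0$ and $d(z_i,Tz_{i-1})\le\epsilon_i$ for $1\le i\le n$. Put $s=\sum_i\epsilon_i\lambda_0^{-i}$. If $sD_n(z)\le r_1$, then $d(z_i,T^iz)\le C_0sD_i(z)$ for $i\le n$.*

*Proof.* Lift to $\mathbb R^2$ and put $d_i=|z_i-T^iz|_{T^iz}$. Taylor's formula gives
$$d_{i+1}\le J^u(T^iz)(1+Cd_i)d_i+C\epsilon_{i+1},$$
and hence $d_i\le CsD_i\prod_{j<i}(1+Cd_j)$. If $d_j\le2CsD_j$ for all $j<i$, then $\sum_{j<i}d_j=O(r_1)$, because the $D_j$ grow geometrically. For small $r_1$ the product is at most $2$, which closes the induction. ∎

Let $h=1/N$. Enclose each square $Q\in\mathcal G_N$, with centre $z_Q$, in a local product rectangle $\hat Q$ of diameter $O(h)$. Let $n^+(Q)$ be the first $n$ with $hD_n(z_Q)\ge r_0$, where $r_0$ is a small constant depending only on $T$. Define $n^-(Q)$ likewise for $T^{-1}$.

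By Lemma 4, a $2h$-pseudo-orbit $(z_i)$ starting in $\hat Q$ satisfies $d(z_i,T^iz_Q)\le C\lambda_0^{i-n^+}$ for $i\le n^+$. Hölder continuity gives
$$\sum_{i<n^+(Q)}\log J^u(z_i)=\log N+O(1).\tag{13}$$

Fix an integer $R$ with $\lambda_0^R\ge\Lambda^2$. Fix $0<\eta<1/4$ with
$$2\eta\log\Lambda\le\sigma/4,\qquad 2\eta\|\psi\|_\infty\le\sigma/12 .$$
Let $J$ be a large integer, and put $\ell=\lfloor\eta J\rfloor$ and $L=\lceil\Lambda^{2J}\rceil$. Constants below do not depend on $J$ or $N$. We fix $J$ first and then let $N\to\infty$.

Lemma 4 and (13) have the following consequence.

> **(T)** Let $z\in Q$. Suppose $\epsilon_i\le2h$ for all $i$, and $\epsilon_i\le2h/L$ for $i\le RJ$. Then $d(z_i,T^iz)\le C\Lambda^{-J}$ for $i\le n^+(Q)+J$.

Indeed $s\le Ch\Lambda^{-2J}$ and $D_{n^++J}(z)\le C\Lambda^J/h$.

### 6.2 Two subsets of each square

For $z\in\hat Q$ put
$$\alpha(z)=\frac1J\sum_{i=1}^J\psi\big(T^{-n^-(Q)-i}z\big),$$
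so that $e^{-J\alpha(z)}=|\det DT^{-J}|(T^{-n^-}z)$.

The integral of $|\det DT^{-J}|$ along any stable segment of bounded length is bounded independently of $J$. To see this, thicken short pieces of the segment by local unstable leaves. The integrand varies by a bounded factor along each such leaf, area is comparable to the product of arclengths, and the integral over the torus is $1$.

By (13) for $T^{-1}$, the map $T^{-n^-}$ stretches stable segments of $\hat Q$ by a factor comparable to $N$. Integrating along these segments and then across them gives $\int_Qe^{-J\alpha}\,dm\le Ch^2$. Hence
$$m\{z\in Q:\alpha(z)\le-\sigma/3\}\le Ch^2e^{-\sigma J/3}.\tag{14}$$

A fixed fraction of $Q$ is filled by unstable segments of length $h/2$. By (13), $T^{n^+}$ maps them with bounded distortion onto segments of length comparable to $1$. By minimality of the unstable foliation there is $k_0=k_0(T,r)$ such that the $T^{k_0}$-image of the middle third of any such segment contains a point whose whole forward orbit stays within $r/2$ of $p$. Points within $c\Lambda^{-2\ell}$ of this point along the leaf stay within $r$ of $p$ for $2\ell$ steps. Therefore
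$$m\{z\in Q:\ d(T^{n^++k_0+i}z,p)\le r\text{ for }0\le i\le2\ell\}\ge ch^2\Lambda^{-2\ell}\ge ch^2e^{-\sigma J/4}.\tag{15}$$

Let $E_Q$ be the union of the squares of $\mathcal G_{LN}$ in $Q$ that meet $\{\alpha\le-\sigma/2\}$. Let $U_Q$ be the union of those that meet the set in (15).

For large $J$ we have $k_0+2\ell\le J$. Applying (T) to two points of one fine square shows that $\alpha\le-\sigma/3$ on $E_Q$. It also shows that points of $U_Q$ satisfy the condition in (15) with $2r$ in place of $r$. By (14) and (15), for large $J$,
$$m(E_Q)\le m(U_Q).\tag{16}$$

### 6.3 The partition

By Rokhlin's lemma and regularity of $\mu_T$, there is an open set $O$ with $\mu_T(O)>1/(2RJ)$ such that $\overline O,T\overline O,\dots,T^{RJ}\overline O$ are disjoint. Call $Q\in\mathcal G_N$ *active* if it meets $O$.

Obtain $\mathcal P_N$ from $\mathcal G_{LN}$ by making $E_Q\cup U_Q$ a single cell in every active square. This is an $(N,L)$-partition.

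Suppose that $\mu_{\mathcal P_N}\to\mu_T$ along a subsequence. Let $(Z_t)_{t\in\mathbb Z}$ be the stationary chain, and put $Y_t=TZ_{t-1}$. The points $Y_t$ and $Z_t$ lie in a common square $Q_t\in\mathcal G_N$. Call $t$ active if $Q_t$ is active.

The jump $d(Y_t,Z_t)$ is at most $2h$, and at most $2h/L$ at inactive times. For large $N$, active times are more than $RJ$ apart, and a given time is active with probability at least $1/(2RJ)$.

Call an active time $t$ *successful* if $Y_t\notin E_{Q_t}$ or $Z_t\in U_{Q_t}$. By (16), a given time is successful with probability at least $1/(4RJ)$.

Call a time $s$ *atypical* if
$$\frac1J\sum_{i=0}^{J-1}\psi(Z_{s+i})\ge-\frac{3\sigma}4\qquad\text{or}\qquad Z_s,\dots,Z_{s+\ell}\in\overline B(p,3r).$$
Each successful time $t$ produces $\ell$ consecutive atypical times. Write $n^\pm=n^\pm(Q_t)$.

* Suppose $Y_t\notin E_{Q_t}$, so $\alpha(Y_t)>-\sigma/2$. Apply (T) to the backward pseudo-orbit $(Y_{t-i})$. For large $J$ and $N$, the average of $\psi(Z_s)$ over $t-n^--J\le s<t-n^-$ exceeds $-2\sigma/3$. Shifting this window by at most $\ell$ changes the average by at most $\sigma/12$. So the $\ell$ times starting at $t-n^--J$ are atypical.
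* Suppose $Z_t\in U_{Q_t}$. Apply (T) to $(Z_{t+i})$. The $\ell$ times starting at $t+n^++k_0$ are atypical.

These blocks overlap very little. Let $\Sigma(t)$ be a cumulative sum with increments $\Sigma(t+1)-\Sigma(t)=\log J^u(Z_t)$. For active times $t<t'$, (13) gives
$$\Sigma\big(t'+n^+(Q_{t'})\big)-\Sigma\big(t+n^+(Q_t)\big)\ge RJ\log\lambda_0-O(1)\ge J\log\Lambda .$$
So the two arguments of $\Sigma$ differ by at least $J$, and distinct future blocks are disjoint. The same argument for $T^{-1}$ applies to past blocks. Each atypical time is therefore counted at most twice.

For fixed $N$ the numbers $n^\pm$ are bounded. Counting over long time intervals and taking expectations, we obtain
$$\mathbb P(0\text{ is atypical})\ge\frac\ell2\cdot\frac1{4RJ}\ge\frac{\eta}{16R}.\tag{17}$$

On the other hand, along our subsequence $(Z_0,\dots,Z_J)$ converges in law to $(z,Tz,\dots,T^Jz)$ with $z\sim\mu_T$. Being atypical is a closed condition. So the upper limit of the left side of (17) is at most
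$$\mu_T\Big\{\frac1J\sum_{i<J}\psi\circ T^i\ge-\frac{3\sigma}4\Big\}+\mu_T\Big(\bigcap_{i=0}^{\ell}T^{-i}\overline B(p,3r)\Big).$$
Both terms tend to zero as $J\to\infty$, by the ergodic theorem. Fixing $J$ so large that their sum is below $\eta/(16R)$ contradicts (17). ∎

## 7. Convergence: proof of Theorem D(2)

By (F2), $\mu_T=\rho m$ with $\rho$ smooth and positive. Work in $L^2(\mu_T)$. Let $u=d\mu_{\mathcal P}/d\mu_T$, let $Vf=f\circ T^{-1}$, and let $E$ be conditional expectation on $\mathcal P$ with respect to $\mu_T$. The operator $V$ is unitary.

On each cell $u$ is a constant divided by $\rho$, so $\|u-Eu\|\le CN^{-1}\|u\|$. Equation (1) says that $EVu=Eu$. Therefore
$$\|Vu-Eu\|^2=\|Vu\|^2-\|EVu\|^2=\|u\|^2-\|Eu\|^2=\|u-Eu\|^2 .$$
It follows that $\|Vu-u\|\le CN^{-1}\|u\|$. Thus $w=u-1$ satisfies
$$\|V^nw-w\|\le CnN^{-1}\|u\|.\tag{18}$$

The function $\rho u$ is constant on cubes of side $1/(LN)$. So translating $u$ by at most $\delta\le1/(LN)$ changes it by at most $C(LN\delta)^{1/2}\|u\|$ in norm.

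Mollify $u$ at scale $\delta=N^{-5}$ and subtract the $\mu_T$-mean. This gives a function $\tilde w$ of mean zero with
$$\|w-\tilde w\|\le CN^{-2}\|u\|,\qquad\|\tilde w\|_{C^1}\le CN^{5(d+1)}\|u\| .$$
By exponential mixing, $|\langle V^n\tilde w,\tilde w\rangle|\le N^{-2}\|u\|^2$ for some $n\le C\log N$. Hence $|\langle V^nw,w\rangle|\le CN^{-2}\|u\|^2$. Together with (18), this gives
$$\|w\|^2\le C\frac{\log N}N\|u\|\|w\|+CN^{-2}\|u\|^2 .$$
So $\|w\|\le CN^{-1}\log N\,\|u\|$. Since $\|u\|\le1+\|w\|$, we conclude that $\|w\|=O(N^{-1}\log N)$. ∎
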